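\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title[Fixed point moments and random generators]{Fixed point moments, expansion and diameter for random generators of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the character decomposition of moments of the fixed point count to study the Cayley graph of $d$ independent uniform elements of $S_n$. For every $\eps>0$ we prove that $n^{\eps}$ random elements give an expander, where the Alon--Roichman theorem asks for order $n\log n$. We also prove that $O(\log\log n)$ random elements mix in $n^{1+o(1)}$ steps, and that for fixed $d\geq2$ the diameter is at most $n^{1+2^{1-d}+o(1)}$. In particular, two random permutations have diameter at most $n^{3/2+o(1)}$, down from $n^{2+o(1)}$. The main ingredient is a spectral gap for the action on $k$-tuples with $k$ as large as $n^{1-2^{1-d}-o(1)}$.
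\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A theorem of Alon and Roichman \cite{AR94} says that $O(\log|G|)$ random elements turn any finite group $G$ into an expander. For finite simple groups of Lie type and bounded rank, two random elements are enough \cite{BG08,BGGT15}. For $S_n$, two questions have been open for a long time; see \cite{HSZ15,K07,L12}. How many random elements are needed for expansion? How small is the diameter when the number of random elements is bounded? The best answers known to us are $O(n\log n)$ elements and diameter $n^{2+o(1)}$. We show that the first can be lowered to any positive power of $n$, and that the exponent in the second tends to its least possible value, $1$, as the number of generators grows.

We first fix notation. For a partition $\lambda\vdash n$, let $\lambda'$ be its transpose, $\bar\lambda=(\lambda_2,\lambda_3,\dots)$, and $d_\lambda$ the dimension of the irreducible representation $S^\lambda$. The \emph{level} of $\lambda$ is $|\bar\lambda|=n-\lambda_1$. We write $a_j(\sigma)$ for the number of $j$-cycles of $\sigma$ and $(x)_k=x(x-1)\cdots(x-k+1)$. A \emph{$k$-tuple} always has distinct entries in $[n]$. Throughout, $g_1,g_2,\dots$ are independent uniform elements of $S_n$, and
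\[
Q_d=\frac12+\frac1{4d}\sum_{i=1}^d\left(g_i+g_i^{-1}\right)
\]
is the step distribution of the lazy walk they drive. Let $\gamma_d(k)$ be the spectral gap of this walk acting on $k$-tuples. Then $\gamma_d=\gamma_d(n)$ is the spectral gap on $S_n$ itself. ``With high probability'' means with probability tending to $1$ as $n\to\infty$.

Our argument is related to the method of Arcona \cite{A25}. There, powers of $a_j$ are decomposed into irreducible characters with explicit multiplicities, and the known spectrum of a walk then gives the moments of its cycle counts. We use the same identity in the opposite direction. For $j=1$ the multiplicities are nonnegative and exponentially large, so even a rough upper bound on a high moment of $a_1$ forces a spectral gap. This leads to our central result.

\begin{theorem}\label{thm:tuples}
\begin{enumerate}
\item[(a)] Let $k_d=\lfloor n^{1-2^{1-d}}(\log n)^{-7}\rfloor$. With high probability,
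\[
\gamma_d(k_d)\geq(\log n)^{-5d}\qquad\text{for all }2\leq d\leq\log n.
\]
\item[(b)] For every $\eps\in(0,1/2)$ there are an integer $d$ and a constant $\gamma>0$, depending only on $\eps$, such that $\gamma_d(\lfloor n^{1-\eps}\rfloor)\geq\gamma$ with high probability.
\end{enumerate}
\end{theorem}

For a bounded number of generators, a gap was known for fixed $k$ \cite{FJRST98,BC19,CGTV24}, and by work of Cassidy \cite{C24} for $k$ up to a small power of $n$. Cassidy's gap is asymptotically optimal, which ours is not, and we use it for the low levels.

We give three applications. The first concerns the diameter.

\begin{theorem}\label{thm:diam}
Fix $d\geq2$. With high probability, $\langle g_1,\dots,g_d\rangle$ contains $A_n$, and its Cayley graph with respect to $g_1^{\pm1},\dots,g_d^{\pm1}$ has diameter
\[
O\left(n^{1+2^{1-d}}(\log n)^{11}\right).
\]
\end{theorem}

For two random generators, Babai and Hayes \cite{BH05} proved the bound $n^{7+o(1)}$. Schlage-Puchta \cite{SP12} improved it to $O(n^3\log n)$, and Helfgott, Seress and Zuk \cite{HSZ15} to $n^2(\log n)^{O(1)}$. Eberhard and Jezernik \cite{EJ22} obtained $O(n^2\log n)$ for three. Theorem \ref{thm:diam} gives exponent $3/2$ for two generators, $5/4$ for three, and at most $1+\eps$ for $\lceil\log_2(1/\eps)\rceil+2$. Counting words shows that the diameter is at least of order $n\log n$ for every fixed $d$.

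The second application shows that the Alon--Roichman theorem is not sharp for $S_n$, even up to a power.

\begin{theorem}\label{thm:expand}
For every $\eps>0$ there is $c(\eps)>0$ such that, if $d=d(n)\geq n^{\eps}$, then $\gamma_d\geq c(\eps)$ with high probability.
\end{theorem}

The refinements in \cite{LR04,LS04} replace $\log|G|$ by the logarithm of the sum of the character degrees, which for $S_n$ is still of order $n\log n$. Kassabov \cite{K07} constructed expanding generating sets of bounded size, but they are not random.

In the third application we allow the gap to decay slowly, and far fewer generators suffice.

\begin{theorem}\label{thm:loglog}
There is an absolute constant $C$ such that, if $d=d(n)\geq C\log\log n$, then with high probability
\[
\gamma_d\geq\exp\left(-C(\log\log n)^2\right).
\]
In particular, the walk $Q_d$ on $S_n$ mixes in at most $n^{1+o(1)}$ steps.
\end{theorem}

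For comparison, the mixing time bound of \cite{HSZ15} for two generators is $n^3(\log n)^{O(1)}$. We do not prove the strongest conjectures in this area, that a bounded number of random generators give an expander and that two of them have diameter $O(n\log n)$.

The exponents in Theorem \ref{thm:tuples} can be explained as follows. Suppose that $g_1,\dots,g_d$ already mix $j$-tuples. Form a word in which a new generator $g$ occurs about $m$ times, separated by well mixed words in the old generators, and follow $k$ points through it. If $km\ll n$, there is room for each point to use a value of $g$ that nothing else uses. The point then returns to its start with probability about $1/n$, so the $k$th factorial moment of $a_1$ is not much more than $1$. For this to work, the separating words must prevent crowding except with probability about $n^{-k}$, which requires $jm\gg k$. Both conditions can be met when $k\ll\sqrt{nj}$. Each new generator therefore replaces $n/k$ by its square root.

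Section \ref{sec:prelim} collects the representation theory we need and reverses the moment identity. Sections \ref{sec:diam}, \ref{sec:expand} and \ref{sec:loglog} deduce Theorems \ref{thm:diam}, \ref{thm:expand} and \ref{thm:loglog} from Theorem \ref{thm:tuples}, which is proved in Section \ref{sec:private}.

\section{Preliminaries}\label{sec:prelim}

We always take $n$ sufficiently large. Permutations act on the left, so words are read from right to left. Representations are unitary. We identify a probability on $S_n$ with an element $T$ of the group algebra, and write $\Tr_\lambda T$ for its trace on $S^\lambda$.

\subsection{Representation theory of $S_n$}\hfill\\

Put $r(\lambda)=n-\max(\lambda_1,\lambda_1')$. This vanishes only for the trivial and sign representations. The standard bound on the partition function shows that at most $e^{3\sqrt r}$ partitions have level $r$, and at most $2e^{3\sqrt r}$ have $r(\lambda)=r$. We use two dimension bounds from \cite[Section 2]{LSh04}. First,
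\begin{equation}\label{eq:dim1}
d_\lambda\geq\binom{n-r}{r}\qquad\text{if $\lambda$ has level $r\leq n/2$.}
\end{equation}
Second, $d_\lambda\geq e^{cn}$ if $r(\lambda)>n/3$, with $c>0$ absolute. Together with the branching rule, these give an absolute $c>0$ such that
\begin{equation}\label{eq:dim2}
c\,r\log(en/r)\leq\log d_\lambda\leq r\log n\qquad\text{when }r=r(\lambda)\geq1.
\end{equation}
The following is a weakened form of the character estimate of M\"uller and Schlage-Puchta.

\begin{theorem}[\cite{MSP07}]\label{thm:MSP}
There is an absolute $c>0$ such that, for large $n$ and $1\leq f\leq n/2$, every $\sigma\in S_n$ with $a_1(\sigma)\leq f$ satisfies
\[
|\chi^\lambda(\sigma)|\leq d_\lambda^{\,1-c\log(n/f)/\log n}\qquad\text{for all }\lambda\vdash n.
\]
\end{theorem}

\subsection{Moments of cycle counts}\hfill\\

In \cite[Section 6]{A25}, multiplication by $j\,a_j$ is identified with removing and then adding a rim $j$-hook. Applied to the trivial character, this is the formula of Alon and Kozma \cite{AK13}:
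\begin{equation}\label{eq:rim}
j\,a_j=\sum_{\lambda/(n-j)\text{ a rim hook}}(-1)^{\text{leg length}}\,\chi^\lambda .
\end{equation}
Iterating it gives the decomposition of $(a_j)^k$ in \cite[Theorem 1.1]{A25}. We need the factorial form of the case $j=1$, which goes back to earlier work such as \cite{BHH17,F24}.

\begin{lemma}\label{lem:moment}
If $2k\leq n$, then
\[
(a_1)_k=\sum_{r=0}^k\binom kr\sum_{\bar\lambda\vdash r}d_{\bar\lambda}\,\chi^{(n-r,\bar\lambda)}.
\]
Consequently, if $T$ is a probability on $S_n$ with $\Tr_\mu T\geq0$ for all $\mu\vdash n$, then every $\lambda$ of level $r\leq k$ satisfies
\begin{equation}\label{eq:reverse}
\Tr_\lambda T\leq\binom kr^{-1}\E_T[(a_1)_k].
\end{equation}
\end{lemma}

\begin{proof}
The function $(a_1)_k$ counts fixed $k$-tuples, so it is the character induced from the trivial character of $S_{n-k}$. The multiplicity of $\chi^\lambda$ is the number of ways to pass from $(n-k)$ to $\lambda$ by adding boxes one at a time. Since $2k\leq n$, the $k-r$ boxes added to the first row share no column with $\bar\lambda$, and this number is $\binom krd_{\bar\lambda}$. For \eqref{eq:reverse}, take expectations under $T$ and keep one term.
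\end{proof}

Using a large multiplicity to exclude an eigenvalue is an idea of Sarnak and Xue \cite{SX91}. Here the multiplicity comes from the binomial coefficient, so it is available even when $d_{\bar\lambda}=1$.

\subsection{Random walks driven by random generators}\hfill\\

In any representation we have $0\leq Q_d\leq1$ and
\begin{equation}\label{eq:energy}
\langle v,(1-Q_d)v\rangle=\frac1{4d}\sum_{i=1}^d\|g_iv-v\|^2 .
\end{equation}
The representation on $k$-tuples contains exactly the $S^\lambda$ of level at most $k$, and contains the trivial one once. Hence $\gamma_d(k)$ is the least eigenvalue of $1-Q_d$ on the $S^\lambda$ with level between $1$ and $k$. By \eqref{eq:energy}, $\gamma_{d+1}(k)\geq\frac d{d+1}\gamma_d(k)$.

\begin{definition}
A random permutation $x$ is \emph{$k$-uniform} if $|(n)_k\PP(xt=t')-1|\leq1/n$ for all $k$-tuples $t,t'$.
\end{definition}

A $k$-uniform permutation is also $j$-uniform for $j\leq k$. The spectral theorem gives $|Q_d^\ell(t,t')-1/(n)_k|\leq e^{-\gamma_d(k)\ell}$. Thus
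\begin{equation}\label{eq:uniform}
Q_d^{\ell}\text{ is $k$-uniform whenever }\ell\geq2k\log n/\gamma_d(k).
\end{equation}

Cassidy \cite{C24} proved that, for $k\leq n^{1/20-\eps}$, the nontrivial adjacency eigenvalues of the Schreier graph of $g_1,g_2$ on $k$-tuples are at most $2\sqrt3+o(1)$ with high probability. We use only the following consequence.

\begin{theorem}[\cite{C24}]\label{thm:cassidy}
With high probability, $\gamma_2(\lfloor n^{1/25}\rfloor)\geq1/20$.
\end{theorem}

Let $\Pi_d^\lambda(\delta)$ be the spectral projection of $Q_d$ on $S^\lambda$ for the interval $[1-\delta,1]$. If it vanishes, then $1-Q_d\geq\delta$ on $S^\lambda$. The next lemma describes the effect of one more generator.

\begin{lemma}\label{lem:rank}
Let $d\geq2$, $0<\delta\leq1/(d+1)$ and $\Pi=\Pi_d^\lambda(\delta)$. The rank of $\Pi_{d+1}^\lambda(\delta/100)$ is at most the number of singular values of $\Pi g_{d+1}\Pi$ that are at least $1/2$. In particular,
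\begin{equation}\label{eq:square}
\E\left[\rank\Pi_{d+1}^\lambda(\delta/100)\,\middle|\,g_1,\dots,g_d\right]\leq\frac{4(\rank\Pi)^2}{d_\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Write $g=g_{d+1}$ and let $v$ be a unit vector in the range of $\Pi_{d+1}^\lambda(\delta/100)$. By \eqref{eq:energy}, $\|gv-v\|^2\leq4(d+1)\delta/100\leq1/25$, and
\[
\delta\|v-\Pi v\|^2\leq\langle v,(1-Q_d)v\rangle\leq\frac{3\delta}{200}.
\]
So $\|\Pi g\Pi v-v\|\leq2\|v-\Pi v\|+\|gv-v\|<1/2$, and $\|\Pi g\Pi v\|>1/2$. The first claim follows from the min-max principle. The sum of the squared singular values is $\Tr(\Pi g\Pi g^{-1})$. By Schur's lemma its mean is $(\rank\Pi)^2/d_\lambda$, which gives \eqref{eq:square}.
\end{proof}

\section{Diameter for a fixed number of generators}\label{sec:diam}

We find a short word that moves about $k_d$ points, and then use Theorem \ref{thm:tuples} to reach all of its conjugates. The first step, raising a permutation with a long cycle to a power, is in the spirit of \cite{BH05,SP12,HSZ15}.

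\begin{lemma}\label{lem:start}
With high probability, some word of length $O(n\log n)$ in $g_1,g_2$ moves between $n/20$ and $n/5$ points.
\end{lemma}

\begin{proof}
Let $F=\sum_{0.8n\leq j\leq0.9n}a_j$, the indicator of having a cycle with length in this range. Write $F=\sum_\lambda F_\lambda\chi^\lambda$, so that $\sum_\lambda F_\lambda^2\leq1$. By \eqref{eq:rim}, $F_{(n)}\to\log(9/8)$ and $F_{(1^n)}=0$.

Let $w_i=g_1^ig_2$ for $1\leq i\leq\log n$. Since $\E\,a_1(g_1^i)\leq i$, with high probability each $g_1^i$ in this range has at most $\sqrt n$ fixed points. Condition on such a $g_1$. Each $w_i$ is uniform, and for $i>i'$ Schur orthogonality gives
\[
\operatorname{Cov}\left(F(w_i),F(w_{i'})\right)=\sum_{\lambda\neq(n)}F_\lambda^2\,\frac{\chi^\lambda(g_1^{i-i'})}{d_\lambda}.
\]
This is $o(1)$ uniformly, by Theorem \ref{thm:MSP} and \eqref{eq:dim2}. By Chebyshev's inequality, with high probability some $w_i$ has a cycle of length $j\in[0.8n,0.9n]$.

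Given that a uniform $w$ has such a $j$-cycle, it is uniform on the other points. The expected number of those points fixed by $w^j$ is at most the number of divisors of $j$, hence at most $2\sqrt n$. By Markov's inequality and a union bound over $i$, with high probability this number is at most $n/20$ for each relevant $w_i$. Then $w_i^j$ is the required word.
\end{proof}

Commutators shrink supports, as in \cite{BBS04}. We also need to keep the support from becoming too small.

\begin{lemma}\label{lem:comm}
Let $k\to\infty$ with $k=o(n)$, and suppose $Q_d^\ell$ is $k$-uniform. Let $x$ be a word of length at most $L$ moving $\sigma$ points, where $k<\sigma\leq n/5$. Then some commutator $x'$ of length at most $4L+4\ell$ satisfies
\[
\lfloor k/100\rfloor\leq|\supp x'|\leq\max(k,4\sigma^2/n).
\]
\end{lemma}

\begin{proof}
Put $s=\lfloor k/100\rfloor$. Choose $s$ disjoint pairs $(z_i,xz_i)$ in $\supp x$, distinct points $p_i\notin\supp x$, and distinct points $p_i'\in\supp x$. Sample $u$ from $Q_d^\ell$ conditioned on $uz_i=p_i$ and $uxz_i=p_i'$ for all $i$. Set $y=uxu^{-1}$ and $x'=(yx)^{-1}xy$. We have $yxp_i=p_i'$ and $xyp_i=xp_i'\neq p_i'$, so $x'$ moves every $p_i$.

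Let $I=\supp x\cap\supp y$. Then $xy$ and $yx$ agree outside $I\cup x^{-1}I\cup y^{-1}I$. By $k$-uniformity, an unconstrained point is sent by $u$ to any given point with probability at most $1.1/n$. Hence $\E|I|\leq s+1.1\sigma^2/n$. For some $u$ we therefore have $|\supp x'|\leq3s+3.3\sigma^2/n\leq\max(k,4\sigma^2/n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
Let $k=k_d$. By Theorem \ref{thm:tuples}(a) and \eqref{eq:uniform}, with high probability $Q_d^\ell$ is $k$-uniform for some $\ell=O(k(\log n)^{5d+1})=o(n)$.

Start from the word of Lemma \ref{lem:start} and apply Lemma \ref{lem:comm} until the support has size at most $k$. The quantity $4\sigma/n$ starts at $4/5$ or less and is at least squared by every step but the last. So there are at most $\log_2\log n+O(1)$ steps. We obtain an even permutation $x$ of length $O(n\log^3n)$ with $\lfloor k/100\rfloor\leq|\supp x|\leq k$.

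Words of length at most $\ell$ carry any $k$-tuple to any other. Hence every element of the $S_n$-conjugacy class $\mathcal C$ of $x$ has length $O(n\log^3n)$. Also $|\mathcal C|\geq\binom n{|\supp x|}\geq2^{\lfloor k/100\rfloor}$. Liebeck and Shalev \cite{LSh01} proved that a nontrivial normal subset $\mathcal C$ of a nonabelian finite simple group $G$ satisfies $\mathcal C^j=G$ for all $j\geq C\log|G|/\log|\mathcal C|$, with $C$ absolute. So every element of $A_n$ has length
\[
O\left(\frac{n\log n}{k}\cdot n\log^3n\right)=O\left(n^{1+2^{1-d}}(\log n)^{11}\right).
\]
If some generator is odd, one more letter reaches the odd permutations.
\end{proof}

\section{Expansion with $n^{\eps}$ generators}\label{sec:expand}

A gap on $k$-tuples does not directly give a gap at higher levels. It does show that almost invariant vectors are exponentially rare in every representation.

\begin{lemma}\label{lem:rare}
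There is an absolute $c_1>0$ with the following property. Let $n^{2/3}\leq k\leq n/16$ and suppose $\gamma_d(k)\geq\gamma>0$. For $\lambda$ with $r(\lambda)\geq1$, put
\[
s=\min(k,r(\lambda)),\qquad h(\lambda)=\frac{s\log^2(n/s)}{\log n}.
\]
Then for $0<\delta\leq c_1\gamma\,(\log(n/k)/\log n)^2$,
\begin{equation}\label{eq:rare}
\rank\Pi_d^\lambda(\delta)\leq e^{-c_1h(\lambda)}d_\lambda .
\end{equation}
Moreover $\log d_\lambda\leq(n/k)(\log n)^2h(\lambda)$, and $\sum_\lambda e^{-ah(\lambda)}\to0$ for every fixed $a>0$.
\end{lemma}

\begin{proof}
Write $r=r(\lambda)$ and $h=h(\lambda)$. We have $h\geq s/\log n$ and $r\leq ns/k$, so \eqref{eq:dim2} gives the bound on $\log d_\lambda$. If $r\leq\sqrt n$, then $h\geq r\log n/4$. Otherwise $h\geq\min(r,n^{2/3})/\log n\geq n^{1/6}\sqrt r/\log n$. In both cases $h\geq\sqrt r\log n/4$. At most $2e^{3\sqrt r}$ partitions have $r(\lambda)=r$, so the sum tends to $0$.

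Let $\ell=\lceil2s\log n/\gamma\rceil$ and sample $x$ from $Q_d^\ell$. By \eqref{eq:uniform}, $\E(a_1(x))_s\leq2$. Put $f=\sqrt{ns}$, so that $4s\leq f\leq n/4$. Then
\[
\PP(a_1(x)>f)\leq2(f-s)^{-s}\leq n^{-s/3}\leq e^{-h/3}.
\]
By \eqref{eq:dim2}, $\log d_\lambda\geq cs\log(n/s)$. Theorem \ref{thm:MSP} now bounds $|\chi^\lambda(x)|$ when $a_1(x)\leq f$, and we get $\Tr_\lambda Q_d^\ell\leq2e^{-c_2h}d_\lambda$ for an absolute $c_2\in(0,1)$.

Take $c_1=c_2/8$. The rank in \eqref{eq:rare} is at most $(1-\delta)^{-\ell}\Tr_\lambda Q_d^\ell$, and $(1-\delta)^{-\ell}\leq e^{2\delta\ell}\leq e^{6c_1h}$. Since $h\to\infty$ uniformly in $\lambda$, this proves \eqref{eq:rare}.
\end{proof}

We now apply the matrix Chernoff method of \cite{AW02}. It is applied to single generators in \cite{LR04,LS04}. The gain here comes from applying it to the projections of Lemma \ref{lem:rare}.

\begin{proof}[Proof of Theorem \ref{thm:expand}]
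We may assume $\eps\leq1/2$. Put $k=\lfloor n^{1-\eps/2}\rfloor$, and let $d_0,\gamma$ be given by Theorem \ref{thm:tuples}(b) for $\eps/2$. Form $R=\lfloor d/d_0\rfloor$ disjoint blocks of $d_0$ generators. Call a block \emph{good} if its walk has gap at least $\gamma$ on $k$-tuples. By Markov's inequality, with high probability at least $R/2$ blocks are good.

Put $\delta=c_1\gamma\eps^2/4$ and fix $\lambda$ with $r(\lambda)\geq1$. If block $b$ is good, let $X_b$ be the spectral projection of its walk on $S^\lambda$ for $[1-\delta,1]$. Otherwise let $X_b=0$. The $X_b$ are independent, and their laws are invariant under conjugation by $S_n$. By Schur's lemma and \eqref{eq:rare}, $\E X_b$ is a scalar no larger than $\theta=e^{-c_1h(\lambda)}$.

The Ahlswede--Winter inequality states that $\E\Tr e^{\tau\sum_bX_b}\leq d_\lambda\prod_b\|\E e^{\tau X_b}\|$ for independent self-adjoint $X_b$. Take $e^\tau=1/\theta$. Since $e^{\tau X_b}=1+(e^\tau-1)X_b$, each factor is at most $2$. Therefore
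\[
\PP\Big(\Big\|\sum_bX_b\Big\|\geq R/4\Big)\leq d_\lambda2^R\theta^{R/4}\leq e^{-h(\lambda)}.
\]
The last step uses $\log d_\lambda\leq2n^{\eps/2}(\log n)^2h(\lambda)$ and $R\geq n^\eps/(2d_0)$.

By Lemma \ref{lem:rare} these probabilities sum to $o(1)$. So with high probability, on every $S^\lambda$ with $r(\lambda)\geq1$,
\[
1-Q_d\geq\frac{d_0}{d}\sum_{b\text{ good}}\delta(1-X_b)\geq\frac{d_0\delta}{d}\cdot\frac R4\geq\frac\delta8 .
\]
On the sign representation, $1-Q_d$ is the proportion of odd generators, which exceeds $1/4$ with high probability.
\end{proof}

\section{Mixing with $O(\log\log n)$ generators}\label{sec:loglog}

By \eqref{eq:square}, one more generator roughly squares the proportion of almost invariant vectors. Theorem \ref{thm:tuples} gives a starting point from which $O(\log\log n)$ squarings remove them all.

\begin{proof}[Proof of Theorem \ref{thm:loglog}]
Let $d_1=\lceil\log_2\log n\rceil+1$ and $k=k_{d_1}$, so that $n/(3\log^7n)\leq k\leq n/16$. With high probability $\gamma_{d_1}(k)\geq\gamma:=(\log n)^{-5d_1}$, and we condition on $g_1,\dots,g_{d_1}$ satisfying this. Put $\delta=c_1\gamma/\log^2n$, and let $t=O(\log\log n)$ be the least integer with $c_1(3/2)^t>3\log^9n$.

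For $\lambda$ with $r(\lambda)\geq1$, let $\theta_i=\exp(-c_1(3/2)^ih(\lambda))$ and consider the statement
\begin{equation}\label{eq:induct}
\rank\Pi_{d_1+i}^\lambda(100^{-i}\delta)\leq\theta_id_\lambda .
\end{equation}
It holds for $i=0$ by Lemma \ref{lem:rare}. Suppose it holds for some $i<t$. By \eqref{eq:square} and Markov's inequality, it fails for $i+1$ with probability at most $4\theta_i^2/\theta_{i+1}=4\theta_i^{1/2}$. The sum of these probabilities over $i$ and $\lambda$ is at most $8\sum_\lambda e^{-c_1h(\lambda)/2}=o(1)$.

Since $\log d_\lambda\leq3(\log n)^9h(\lambda)$, the right side of \eqref{eq:induct} is less than $1$ when $i=t$. So the projection vanishes. With high probability one of the first $d_2=d_1+t$ generators is odd, which gives gap at least $1/d_2$ on the sign representation. Hence, with high probability,
\[
\gamma_{d_2}\geq\gamma':=100^{-t}\delta\geq\exp\left(-O((\log\log n)^2)\right).
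\]

For $d\geq d_2$, form $\lfloor d/d_2\rfloor$ disjoint blocks of size $d_2$. With high probability at least half of them have gap at least $\gamma'$, and then \eqref{eq:energy} gives $\gamma_d\geq\gamma'/4$. Finally, the total variation distance to uniform after $\ell$ steps is at most $\sqrt{n!}\,e^{-\gamma_d\ell}$, which gives the mixing time.
\end{proof}

\section{Private edges and proof of Theorem \ref{thm:tuples}}\label{sec:private}

It remains to bound the moments that enter \eqref{eq:reverse}. Revealing a random permutation along the trajectories of a word is a technique of Broder and Shamir \cite{BS87}; see also \cite{FJRST98,EJ22}. Our trajectories are long enough to collide many times, and we do not classify the collisions. Instead we look for a single letter at which few collisions occur.

\subsection{Private edges}\hfill\\

The \emph{edges} of a permutation $g$ are the pairs $(p,gp)$, with \emph{tail} $p$ and \emph{head} $gp$. Consider a word
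\begin{equation}\label{eq:word}
w=h_Mg^{e_M}\cdots h_1g^{e_1}h_0,\qquad h_i\in S_n,\quad e_i=\pm1,
\end{equation}
and follow the entries of a $k$-tuple $t$ as its letters are applied. At each of the $M$ occurrences of $g^{\pm1}$, the $k$ trajectories cross $k$ distinct edges of $g$, forwards or backwards.

\begin{definition}
A crossing is \emph{private} if its edge is not crossed at any other occurrence by any of the $k$ trajectories. The tuple $t$ is \emph{$\eta$-regular} for $w$ if, at some occurrence, at most $\eta k$ of the crossings are not private.
\end{definition}

\begin{lemma}\label{lem:private}
In \eqref{eq:word}, let the $h_i$ be fixed and let $g$ be uniform. Suppose $0<\eta<1$, $\eta k\geq8$ and $kM\leq\eta n/32$. Then the expected number of $\eta$-regular $k$-tuples fixed by $w$ is at most $n^{3\eta k}$.
\end{lemma}

\begin{proof}
Let $u=\lfloor\eta k\rfloor$. Fix a tuple $t$, an occurrence $i$, and a set $I$ of $k-u$ entries of $t$. Let $\mathcal E$ be the event that $wt=t$ and that the entries in $I$ make private crossings at occurrence $i$.

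Reveal $g$ along the whole trajectory of each entry outside $I$. For an entry $p\in I$, reveal $g$ along the trajectory starting at $p$, up to just before occurrence $i$. Also reveal it backwards along the trajectory ending at $p$, down to just after occurrence $i$. At most $kM-(k-u)$ edges have now been revealed.

For $wt=t$ to hold, $g$ must contain $k-u$ distinct edges, determined by what has been revealed, that join the two halves of these trajectories. On $\mathcal E$, none of these edges has been revealed, because they are private. Conditionally on the revealed edges, $g$ is a uniform extension of them. So $\PP(\mathcal E)\leq(n-kM)^{-(k-u)}$. Summing over $t$, $i$ and $I$ gives at most
\[
n^kM\binom ku(n-kM)^{-(k-u)}\leq n^{1+2u}(1-\eta/32)^{-k}\leq n^{3\eta k}.\qedhere
\]
\end{proof}

\subsection{Adding one generator}\hfill\\

\begin{proposition}\label{prop:step}
Fix $g_1,\dots,g_d$ with $d\geq2$ and $\gamma_d(j)\geq\gamma>0$, and let $\ell=\lceil2j\log n/\gamma\rceil$. Let $k,m$ be positive integers, let $0<\eta<1$, and put $q=32km/(\eta n)$. Suppose that
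\begin{equation}\label{eq:conditions}
1\leq j\leq\eta k/8,\qquad q\leq1/2,\qquad 4^mq^{\eta jm/2}\leq n^{-k}.
\end{equation}
Then with probability at least $1-2n^{-2}$ over $g_{d+1}$, every $\lambda$ of level $r\leq k$ and every $0<\delta\leq1/(d+1)$ satisfy
\begin{equation}\label{eq:step}
\rank\Pi_{d+1}^\lambda(\delta/100)\leq\binom kr^{-1}n^{2+3\eta k}\,4^me^{4\delta\ell m}.
\end{equation}
\end{proposition}

\begin{proof}
Write $g=g_{d+1}$ and $B=Q_d^\ell$. Let $x_1,\dots,x_{2m}$ be independent samples from $B$, which is $j$-uniform. The word
\[
w=g^{-1}x_{2m}\,g\,x_{2m-1}\cdots g^{-1}x_2\,g\,x_1
\]
has law $T=(g^{-1}BgB)^m$ given $g$.

We first fix $g$ and a $k$-tuple $t$, and show that $t$ is $\eta$-regular except with probability $n^{-k}$. Call a crossing \emph{old} if its edge was crossed at an earlier occurrence. Call an occurrence \emph{crowded} if more than $\eta k/4$ of its crossings are old. There are at most twice as many non-private crossings as old ones. So if $t$ is not $\eta$-regular, there are more than $\eta km$ old crossings, and hence more than $\eta m/2$ crowded occurrences.

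Condition on $x_1,\dots,x_{i-1}$. The number of old crossings at occurrence $i$ is $N=|x_iY\cap X|$. Here $Y$ is the set of the $k$ current positions, and $X$ is the set of tails or of heads of the edges already crossed, according to the exponent of $g$. Since $|X|\leq2km$, $j$-uniformity gives $\E(N)_j\leq2k^j(2km/n)^j$. If $N>\eta k/4$, then $(N)_j\geq(\eta k/8)^j$. So occurrence $i$ is crowded with conditional probability at most $2(q/2)^j\leq q^j$. A union bound over sets of occurrences shows that $t$ is not $\eta$-regular with probability at most $4^mq^{\eta jm/2}\leq n^{-k}$.

Now average over $g$. Lemma \ref{lem:private}, applied for each value of $x_1,\dots,x_{2m}$, bounds the expected number of regular fixed tuples. The expected number of tuples that are not regular is at most $1$. Thus $\E_g\E_T[(a_1)_k]\leq2n^{3\eta k}$. With probability at least $1-2n^{-2}$, we have $\E_T[(a_1)_k]\leq n^{2+3\eta k}$.

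In every representation, the trace of $T$ is the sum of the $2m$th powers of the singular values of $B^{1/2}gB^{1/2}$. It is therefore nonnegative, and \eqref{eq:reverse} gives $\Tr_\lambda T\leq\binom kr^{-1}n^{2+3\eta k}$.

The projection $\Pi=\Pi_d^\lambda(\delta)$ can be written as $DB^{1/2}=B^{1/2}D$ with $\|D\|\leq(1-\delta)^{-\ell/2}\leq e^{\delta\ell}$. So each singular value of $\Pi g\Pi$ is at most $e^{2\delta\ell}$ times the corresponding singular value of $B^{1/2}gB^{1/2}$. At most $(2e^{2\delta\ell})^{2m}\Tr_\lambda T$ of them can reach $1/2$. Lemma \ref{lem:rank} completes the proof.
\end{proof}

\subsection{Two generators}\hfill\\

With only two generators, the words that do the mixing must themselves use the permutation whose edges we reveal. This creates extra collisions, which we control using the gap on pairs.

\begin{proposition}\label{prop:two}
With high probability, $\gamma_2(k_2)\geq(\log n)^{-6}$.
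\end{proposition}

\begin{proof}
Write $g=g_2$ and $L=\lceil80\log n\rceil$. A \emph{letter} is a formal symbol equal to the identity with probability $1/2$, and to each of $g_1^{\pm1},g^{\pm1}$ with probability $1/8$. A \emph{window} is a sequence of $2L+1$ independent letters.

\medskip\noindent\textit{Step 1: typical pairs.}
A window traces a path from the identity in the Cayley tree of the free group. The edges of this tree labelled by $g$ have the form $(v,gv)$, with tail $v$. Call the window \emph{clean} if its middle letter is $g$ and the path crosses the corresponding tree edge only once. A walk on the $4$-regular tree ever visits a given neighbour of its starting point with probability $1/3$. Applying this before and after the middle letter, a window is clean with probability at least $\frac18(\frac23)^2=\frac1{18}$.

For a clean window, let $v_0$ be the tail of the middle edge. Let $v_1,v_2,\dots$ be the tails for the other letters $g^{\pm1}$; there are at most $2L$ of these, and each differs from $v_0$. Evaluate these words at $(g_1,g)$ and set
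\[
\Phi=\E_{\text{window}}\Big[\mathbf 1_{\text{clean}}\sum_{i\geq1}a_1(v_i^{-1}v_0)\Big].
\]
A nontrivial reduced word of length $b\leq n/2$ in independent uniform permutations has at most $2b^2$ fixed points on average. Indeed, until a trajectory first revisits a point, each step reveals a new value, and this value is a visited point with probability at most $b/(n-b)$. Hence $\E\Phi=O(L^3)$.

Call $(g_1,g)$ \emph{typical} if $\Phi\leq\sqrt n$ and the conclusion of Theorem \ref{thm:cassidy} holds. This happens with high probability. For a typical pair, $Q_2^L$ is $2$-uniform by \eqref{eq:uniform}, and only levels $n^{1/25}<r\leq k_2$ remain to be treated. Fix such an $r$ and set
\[
k=2r,\qquad\eta=\frac1{30\log n},\qquad m=\lceil k\log^4n\rceil,\qquad\ell=(3L+1)m .
\]
Then $k\ell/n=O(\log^{-9}n)$. Let $w$ consist of $\ell$ independent letters. Fix a typical pair and a $k$-tuple $t$. We claim that $t$ is $\eta$-regular for $w$ except with probability $n^{-k}$.

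\medskip\noindent\textit{Step 2: collisions inside a window.}
Cut $w$ into $m$ \emph{periods}, each made of $L$ letters followed by a window. When the middle letter of a window is $g$, call its $k$ crossings \emph{tests}. A period is \emph{good} if its window is clean and at most $\eta k/2$ of its tests share an edge with another crossing in that window.

Condition on the earlier periods, and let $y_1,\dots,y_k$ be the positions at the start of the window. They are the image of a fixed tuple under a $2$-uniform permutation that is independent of the window. In a clean window, the test of trajectory $\alpha$ shares its edge only if $v_0y_\alpha=v_iy_\beta$ for some $i\geq1$ and some $\beta$. This has probability at most $2/(n-1)$ when $\beta\neq\alpha$, and at most $2a_1(v_i^{-1}v_0)/n$ when $\beta=\alpha$. So the expected number of such tests, counted on the clean event, is at most
\[
k\left(\frac{4Lk}{n-1}+\frac{2\Phi}{n}\right)=o(\eta k).
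\]
Each period is therefore good with conditional probability at least $1/20$. By the Chernoff bound, at least $m/40$ periods are good, except with probability $e^{-m/160}$.

\medskip\noindent\textit{Step 3: distant collisions.}
Call a crossing \emph{late} if its edge was crossed more than $L$ steps earlier. For $L<s\leq\ell$, let $Z_s$ be the number of trajectories that, just before step $s$, sit at an endpoint of an edge crossed during the first $s-L-1$ steps. There are at most $\sum_sZ_s$ late crossings.

The variable $Z_s/k$ lies in $[0,1]$ and is determined by the first $s-1$ letters. Given the first $s-L-1$ letters, its mean is at most $p=4k\ell/n$, since $Q_2^L$ is $1$-uniform. A residue class modulo $L$ contains at most $4m$ values of $s$. Using $e^z\leq1+2z$ on $[0,1]$ and conditioning successively, we get $\E\exp(\sum Z_s/k)\leq e^{8pm}$ for the sum over any one class. Hence
\[
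\PP\Big(\sum_sZ_s\geq\frac{\eta km}{200}\Big)\leq L\exp\Big(8pm-\frac{\eta m}{200L}\Big)\leq e^{-ck\log^2n}
\]
for an absolute $c>0$.

Suppose an edge carries a test and also a crossing outside the window of that test. Then it carries a late crossing, and every test on it except the first is late. So at most $2\sum_sZ_s$ tests share an edge with a crossing outside their window. Outside the two exceptional events, this is less than $\eta km/100$, and one of the $m/40$ good periods contains fewer than $\eta k/2$ such tests. At the middle letter of that period, at most $\eta k$ crossings are not private. The exceptional events have total probability at most $n^{-k}$, which proves the claim.

\medskip\noindent\textit{Step 4: the spectral gap.}
Apply Lemma \ref{lem:private} for each value of $g_1$ and each sequence of letters. Together with the claim, it gives
\[
\E\left[\mathbf 1_{\text{typical}}\,\E_{Q_2^\ell}[(a_1)_k]\right]\leq n^{3\eta k}+1\leq2e^{r/5}.
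\]
By Markov's inequality and a union bound, with high probability $\E_{Q_2^\ell}[(a_1)_k]\leq n^2e^{r/5}$ for all $r$ in our range. Since $Q_2\geq0$, \eqref{eq:reverse} shows that every $\lambda$ of level $r$ satisfies
\[
\Tr_\lambda Q_2^\ell\leq\binom{2r}r^{-1}n^2e^{r/5}\leq e^{-r}.
\]
As $\ell=O(r\log^5n)$, we conclude that $1-Q_2\geq1-e^{-r/\ell}\geq(\log n)^{-6}$ on $S^\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tuples}}\hfill\\

\begin{proof}[Proof of part \textup{(a)}]
Proposition \ref{prop:two} covers $d=2$. Suppose $d+1\leq\log n$, and condition on $g_1,\dots,g_d$ with $\gamma_d(k_d)\geq\gamma=(\log n)^{-5d}$. Adding a generator costs at most a factor $2$ at levels up to $k_d$. For a level $k_d<r\leq k_{d+1}$, apply Proposition \ref{prop:step} with
\[
k=2r,\qquad\eta=\frac1{30\log n},\qquad j=\Big\lfloor\frac{\eta k_d}8\Big\rfloor,\qquad m=\Big\lceil\frac{4k\log n}{\eta j}\Big\rceil .
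\]
Then $m=O(k\log^3n/k_d)=o(r)$, and
\[
q=O\left(\frac{k_{d+1}^2\log^4n}{nk_d}\right)=O(\log^{-3}n).
\]
In particular $q\leq1/e$. Since $\eta j\to\infty$, we have $4^mq^{\eta jm/2}\leq e^{-\eta jm/4}\leq n^{-k}$, so \eqref{eq:conditions} holds.

Take $\delta=\g amma/\log^4n$, which gives $\delta\ell m=O(r/\log n)$. The right side of \eqref{eq:step} is then at most $\binom{2r}r^{-1}e^{r/5+o(r)}<1$. So $1-Q_{d+1}\geq\delta/100\geq(\log n)^{-5(d+1)}$ on every $S^\lambda$ of level $r$. The total failure probability over all $r$ and $d$ is at most $2\log n/n$.
\end{proof}

\begin{proof}[Proof of part \textup{(b)}]
In this proof, implied constants depend on $\eps$. Let $\lfloor n^{1/25}\rfloor\leq K\leq n^{1-\eps}$ and put $K'=\lfloor\min(Kn^{\eps/4},n^{1-\eps})\rfloor$. Suppose that, for some constants $d\geq2$ and $\gamma>0$, we have $\gamma_d(K)\geq\gamma$ with high probability. We show that $\gamma_{d+2}(K')$ is then also bounded below by a positive constant with high probability. Starting from Theorem \ref{thm:cassidy}, at most $\lceil5/\eps\rceil$ such steps reach $\lfloor n^{1-\eps}\rfloor$.

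For a level $K<r\leq K'$, apply Proposition \ref{prop:step} with
\[
k=r,\qquad\eta=\frac{\eps}{100},\qquad j=\Big\lfloor\frac{\eta K}8\Big\rfloor,\qquad m=\Big\lceil\frac{8k}{\eps\eta j}\Big\rceil .
\]
Here $m=O(n^{\eps/4})$, so $q=O(n^{-3\eps/4})\leq n^{-\eps/2}$. Thus $4^mq^{\eta jm/2}\leq q^{\eta jm/4}\leq n^{-k}$, and \eqref{eq:conditions} holds.

We also have $m=o(r)$ and $\ell m=O(r\log n/\gamma)$. So there is a constant $0<\delta\leq1/(d+1)$ for which \eqref{eq:step} gives, with high probability and for all $\lambda$ with level $r\in(K,K']$,
\[
\rank\Pi_{d+1}^\lambda(\delta/100)\leq n^{6\eta r}.
\]
By \eqref{eq:dim1}, $d_\lambda\geq(n^\eps/2)^r$. Now \eqref{eq:square} shows that, over $g_{d+2}$, the projection $\Pi_{d+2}^\lambda(\delta/10^4)$ is nonzero with probability at most
\[
4n^{12\eta r}(n^\eps/2)^{-r}\leq n^{-\eps r/2}.
\]
At most $e^{3\sqrt r}$ partitions have level $r$, so these probabilities sum to $o(1)$. Hence $\gamma_{d+2}(K')\geq\min(\gamma/2,\delta/10^4)$ with high probability.
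\end{proof}

\begin{remark}
Lemma \ref{lem:private} requires the trajectories to cross fewer than $n$ edges of $g$ in total. This is why each generator only replaces $n/k$ by its square root. Proving expansion for a bounded number of random generators by this method would need a bound on $\E(a_1)_k$ that remains valid when every edge is crossed many times.
\end{remark}

\end{document}
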